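# On the Recourse of Maximum Matchings under Edge Deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a bipartite graph with $n$ vertices and $m$ edges that loses its edges one at a time, while a maximum matching must be maintained. The cost, called recourse, is the number of edges that enter the matching. An adversary who sees the matching can destroy one of its edges at every step, and the immediate bounds on the worst-case cost are $\Omega(n^2)$ and $O(mn)$. We close this gap up to logarithmic factors. Repairing along a shortest augmenting path costs $O(n\sqrt m\log^2 n+nk\log^3 n)$ in total, where $k$ is the loss in the size of a maximum matching. Every deterministic policy can be made to pay $\Omega(n\sqrt m+nk)$. The worst-case recourse is therefore $\widetilde\Theta(n^2)$ in general, and $\widetilde\Theta(n\sqrt m)$ when a perfect matching survives. The upper bound extends to inputs in which vertices also arrive. Its proof attaches an algebraic dimension to a small random set of vertices and shows that a long repair is likely to lower it.

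## 1. Introduction

### 1.1 Motivation

Many systems assign clients to compatible servers and must revise the assignment as conditions change. Each revision moves a job, a file or a connection. One would like to serve as many clients as possible at all times while moving few of them.

This problem is well studied when clients arrive together with their edges. Bernstein, Holm and Rotenberg (2019) proved that shortest augmenting paths then cost $O(n\log^2 n)$ in total. When single edges arrive, the answer is $\Theta(n^2)$. The upper bound in that case is immediate, since the matching needs repair only when its size grows.

Deletions offer no such bound on the number of repairs. A link may fail, or a client may become ineligible for a server, without any change in the number of clients that can be served. If failures always hit edges in use, there can be $\Theta(m)$ repairs, and a single repair can move $\Theta(n)$ clients. We know of no earlier deterministic bound on the total below $O(mn)$, which is cubic in dense graphs. This leaves three questions.

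- **The cost of deletions.** Is the worst-case recourse quadratic, cubic, or in between?
- **The cost when no service is lost.** If a perfect matching survives all deletions, a policy that knew the future would pay nothing. The same is true of replacements under client arrivals. Is polylogarithmic amortized cost again possible without that knowledge?
- **The choice of repair.** Does a good policy have to plan for later failures, or is the cheapest current repair good enough?

### 1.2 Methodology and Contributions

We count long repairs. Fix a length $\ell$ and, in the analysis only, mark each vertex with probability about $(\log^2 n)/\ell$. We call the marked vertices *ports*. We record which sets of ports can be removed so that the rest of a suitably padded graph still has a perfect matching. A deletion whose cheapest repair has length at least $\ell$ changes this record with probability at least one half.

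With $N$ ports, the record has exponentially many entries. However, it is determined by the minors of a matrix of rational functions with at most $N^2$ entries. A deletion that preserves the matching size and changes the record lowers the transcendence degree of that matrix. At most $N^2$ such changes can therefore occur while the matching size stays fixed.

We obtain the following results.

**(i)** Under arbitrary edge deletions, shortest augmenting paths have total recourse $O(n^2\log^3 n)$. This is optimal up to the logarithmic factor. In a dense graph it amounts to $O(\log^3 n)$ per edge.

**(ii)** If a perfect matching survives, the same policy pays $O(n\sqrt m\log^2 n)$, and every deterministic policy can be forced to pay $\Omega(n\sqrt m)$. Polylogarithmic amortized cost is thus impossible for deterministic policies on sparse graphs.

**(iii)** Both upper bounds are cases of one inequality, which also permits insertions. It holds for every tie-breaking rule and against an adversary who sees the matching.

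Section 2 defines the model. Section 3 states the main theorem and the steps of its proof. Section 4 gives examples, Section 5 reviews related work, and Section 6 describes what remains open. The proofs are collected in the Appendix.

## 2. Model and Problem Statement

### 2.1 Notation and Model

Let $L$ be a set of clients and $R$ a set of servers, with $n=|L|+|R|$. We consider simple bipartite graphs $G_0,G_1,\dots$ on $L\cup R$, and write $\nu(G)$ for the size of a maximum matching of $G$. Throughout,
$$h=\lceil\log_2(4n)\rceil\ge 2 .$$

Each $G_t$ is obtained from $G_{t-1}$ by one *update*. An update either deletes one edge or inserts a set of edges that share an endpoint. It changes $\nu$ by at most one.

**Definition 1 (Policy and recourse).** A policy chooses a maximum matching $M_t$ of $G_t$ after seeing $G_0,\dots,G_t$. Its recourse is $\sum_{t\ge1}|M_t\setminus M_{t-1}|$.

An update may depend on all earlier matchings. The *cost* of an augmenting path is the number of its edges outside the matching.

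**Definition 2 (Neutral and critical updates).** An update is *neutral* if it is a deletion that leaves $\nu$ unchanged. All other updates are *critical*. We write $d$ for the number of neutral updates and $k$ for the number of critical ones.

### 2.2 Update Regimes

#### 2.2.1 Lossless Regime

The graph $G_0$ has $m$ edges, all updates are deletions, and $\nu$ never changes. The main case is that a perfect matching survives. Here $d\le m$ and $k=0$.

#### 2.2.2 Decremental Regime

The graph $G_0$ has $m$ edges and the deletions are unrestricted. Here $d\le m$, and $k\le n/2$ is the total loss in $\nu$.

#### 2.2.3 Mixed Regime

The graph starts with no edges. Each vertex, on either side, arrives once with its edges to the vertices already present. Edges may be deleted at any time, and a vertex departs by losing its edges. There are at most $n$ insertions, and hence at most $n$ decreases of $\nu$. Thus $d\le n^2/4$ and $k\le 2n$.

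## 3. One Policy for the Three Regimes

We analyze the shortest augmenting path policy, abbreviated SAP.

> **Algorithm 1 (SAP).**
> 1. Start with any maximum matching of $G_0$.
> 2. When an edge of the matching is deleted, remove it from the matching.
> 3. After each update, if an augmenting path exists, augment along one of minimum cost.

One augmentation always restores a maximum matching. Our main result is the following.

**Theorem 1.**

- *On every sequence of updates, the recourse of SAP is at most*
$$33\,h^2\,n\sqrt d+106\,h^3\,nk .$$
- *Let $n\ge16$, $n\le m\le n^2$ and $0\le k\le n$. For every deterministic policy there is a graph with at most $n$ vertices and $m$ edges, and a sequence of deletions of which at most $k$ are critical, that forces recourse $\Omega(n\sqrt m+nk)$.*
- *Consequently, the optimal worst-case recourse of deterministic policies is $\widetilde\Theta(n\sqrt m)$ in the lossless regime, for $n\le m\le n^2$. As a function of $n$, it is $\widetilde\Theta(n^2)$ in the decremental and mixed regimes. SAP attains all three bounds.*

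Here $\widetilde\Theta$ hides factors polylogarithmic in $n$.

The proof has the following structure. Section 3.1 reduces maximum matchings to perfect matchings. Section 3.2 recalls facts about disjoint paths. Section 3.3 shows that random ports detect long repairs, and Section 3.4 bounds the number of detections. Section 3.5 gives the lower bounds.

### 3.1 Reduction to Perfect Matchings

Add dummy clients $c'_1,\dots,c'_{|R|}$ and dummy servers $s'_1,\dots,s'_{|L|}$. The enlarged sides $\widehat L$ and $\widehat R$ have $n$ vertices each. The *padded graph* $\widehat G$ consists of $G$ and the following edges:

- $c'_is'_i$, for each $i\le\nu(G)$;
- all edges from $c'_i$ to $R$, for each $i>\nu(G)$;
- all edges from $s'_i$ to $L$, for each $i>\nu(G)$.

A neutral deletion of $e$ turns $\widehat G$ into $\widehat G-e$.

**Lemma 1.** *Every maximum matching $M$ of $G$ extends to a perfect matching $\widehat M$ of $\widehat G$. Suppose that deleting $e\in M$ is neutral, and that every augmenting path for $M-e$ in $G-e$ costs at least $\ell$. Then every $\widehat M$-alternating cycle through $e$ contains at least $\ell$ edges of $\widehat M$.*

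### 3.2 Review of Linkage Properties

For node sets $A,B$ of a directed graph, let $\kappa(A,B)$ be the largest number of node-disjoint paths from $A$ to $B$. A path may consist of a single node. We use two classical results.

- **Menger's theorem.** The number $\kappa(A,B)$ equals the smallest size of a node set that meets every path from $A$ to $B$.
- **Gammoids** (Mason 1972). For a fixed node set $O$, the function $A\mapsto\kappa(A,O)$ is the rank function of a matroid on the nodes.

We also need a standard consequence of Menger's theorem, which is proved in the Appendix.

**Lemma 2.** *If $\kappa(A\cup S,O)=\kappa(A,O)$, then $\kappa(A\cup S,W)=\kappa(A,W)$ for every $W\subseteq O$.*

### 3.3 Long Repairs Are Visible from Random Ports

A *$p$-sample* of a set contains each element independently with probability $p$. The next lemma says that a sparse sample of a ball of large radius is likely to span the center of the ball in the associated gammoid.

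**Lemma 3.** *Let $S$ be a node set in a directed graph with at most $n$ nodes, and let $\lambda\ge2h$ be an integer. Let $F$ be the set of nodes at distance at most $h\lambda$ from $S$, and let $O$ be its complement. If $A$ is a $p$-sample of $F$ with $2h/\lambda\le p\le1$, then*
$$\Pr\big[\kappa(A\cup S,O)=\kappa(A,O)\big]\ge\tfrac34 .$$

**Definition 3 (Visibility).** Fix sets of ports $P\subseteq\widehat L$ and $Q\subseteq\widehat R$. An edge $e$ of a bipartite graph $H$ on $\widehat L\cup\widehat R$ is *visible* if there are $X\subseteq P$ and $Y\subseteq Q$ such that $H-X-Y$ has a perfect matching and $(H-e)-X-Y$ has none.

We apply Lemma 3 at both ends of a matched edge. The ports then supply enough disjoint paths to block every alternating route between the two ends.

**Lemma 4.** *Let $M$ be a perfect matching of $H$, let $e\in M$, and let $\ell\ge8h^2$ be an integer. Suppose that every $M$-alternating cycle through $e$ contains at least $\ell$ edges of $M$. If $P$ and $Q$ are independent $p$-samples of $\widehat L$ and $\widehat R$ with $p=8h^2/\ell$, then $e$ is visible with probability at least $1/2$.*

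### 3.4 The Dimension of a Set of Ports

Take one indeterminate $x_{cs}$ for each pair $(c,s)\in\widehat L\times\widehat R$. Let $\mathbf A(G)$ be the $n\times n$ matrix whose $(c,s)$ entry is $x_{cs}$ if $cs$ is an edge of $\widehat G$, and zero otherwise.

A square submatrix of $\mathbf A(G)$ has nonzero determinant exactly when the corresponding subgraph has a perfect matching, since distinct matchings give distinct monomials (Edmonds 1967). In particular, $\mathbf A(G)$ is invertible. Let
$$\mathbf T(G)=\mathbf A(G)^{-1}[Q,P]$$
be the block of its inverse indexed by the ports.

**Definition 4 (Dimension).** The dimension $\delta(G)$ is the transcendence degree over $\mathbb Q$ of the field generated by the entries of $\mathbf T(G)$. Equivalently, it is the largest number of algebraically independent entries of $\mathbf T(G)$.

Clearly $0\le\delta(G)\le|P||Q|$.

**Lemma 5.** *For fixed $P$ and $Q$:*

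*a) A neutral update does not increase $\delta$. If it deletes an edge that is visible in $\widehat G$, it decreases $\delta$ by at least one.*

*b) A critical update increases $\delta$ by at most $3(|P|+|Q|)$.*

Lemmas 1, 4 and 5 give the estimate from which the upper bound follows by summation.

**Theorem 2.** *In any run of SAP, let $N(\ell)$ be the number of neutral updates followed by an augmentation of cost at least $\ell$. For every integer $\ell\ge8h^2$,*
$$N(\ell)\le\frac{128\,h^4n^2}{\ell^2}+\frac{96\,h^2nk}{\ell}.$$

### 3.5 Lower Bounds

The two terms of Theorem 1 have different causes. The first comes from ignorance of the future. The second can be forced even when the whole input is known.

**Theorem 3.**

*a) For all integers $g,a\ge1$ there is a graph with $2ga+2g$ vertices and $2ga+2g^2$ edges on which every deterministic policy can be forced to pay at least $a\,g(g+1)/2$, by deletions that preserve the existence of a perfect matching.*

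*b) For all integers $q\ge4$ and $1\le b\le q/4$, the path on $2q+1$ vertices has a sequence of $4b$ deletions, $2b$ of them critical, on which every sequence of maximum matchings has recourse at least $bq/2$.*

## 4. Examples and Discussion

### 4.1 Basic Graphs

Let $G$ be a four-cycle, and take its four vertices as ports. The dummy vertices form isolated edges, so $\mathbf T(G)$ is the inverse of a generic $2\times2$ matrix and $\delta=4$. Deleting one edge makes the matrix triangular, up to reordering, and $\delta$ falls to 3. Deleting the opposite edge leaves a perfect matching, with $\delta=2$. Both updates are neutral, and each uses one unit of dimension.

The graph in Theorem 3(a) consists of $g$ paths that begin and end at servers, and $g$ extra clients adjacent to all path ends. Each path must receive one extra client. Moving that client's position from one end to the other shifts every client on the path. The adversary makes the first extra client visit every path at its inconvenient end, and then fixes it on the last path visited. For $g=3$, the three extra clients force $3+2+1$ shifts. In general, paths of length about $\ell$ yield about $(n/\ell)^2$ shifts, which explains the square in Theorem 2.

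### 4.2 The Bounds by Regime

| Input | Immediate upper bound | SAP, by Theorem 1 | Deterministic lower bound |
|---|---|---|---|
| Lossless, $m=\Theta(n)$ | $O(n^2)$ | $O(n^{3/2}\log^2n)$ | $\Omega(n^{3/2})$ |
| Lossless, $m=\Theta(n^2)$ | $O(n^3)$ | $O(n^2\log^2n)$ | $\Omega(n^2)$ |
| Decremental or mixed | $O(n^3)$ | $O(n^2\log^3n)$ | $\Omega(n^2)$ |

The dimension depends on the graph and the ports, but not on the matching. The bound on the total cost of augmentations therefore remains valid if an adversary substitutes any other maximum matching between updates.

## 5. Literature Overview

### 5.1 Recourse under Arrivals

Grove et al. (1995) introduced online matching with replacements and proved a lower bound of $\Omega(n\log n)$. Chaudhuri et al. (2009) matched it for random arrival order and conjectured that it is tight in general. Bosek et al. (2014) obtained $O(n^{3/2})$ for arbitrary order.

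The closest work to ours is the $O(n\log^2n)$ bound of Bernstein, Holm and Rotenberg (2019). We follow their plan of counting augmentations longer than a threshold and summing over thresholds. Their count uses balanced server loads, which rise as clients arrive. These loads cannot measure progress while a perfect matching survives, because they all remain equal to one. The same paper gives the quadratic example for edge arrivals, and Theorem 3(b) is essentially that example reversed in time.

Buchbinder et al. (2024) interpret balanced loads as market prices and extend the upper bound to matroid constraints. Baligacs et al. (2026) prove an $\Omega(n\log^2n)$ lower bound for a variant of the arrival problem that they call malicious.

### 5.2 Dynamic Matching

Much of the work on deletions allows an approximate solution. Bernstein, Probst Gutenberg and Saranurak (2020) maintain approximate bipartite matchings by congestion balancing. Bhattacharya et al. (2023) obtain competitive recourse for approximate dynamic matching. For exact matching, Sankowski (2007) maintains the size of an optimum through dynamic matrix computations. His objective is running time, whereas ours is the number of changes to an explicit matching.

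### 5.3 Algebraic and Sampling Methods

The connection between matchings and symbolic determinants is classical (Edmonds 1967). The nonzero minors of $\mathbf T(G)$ form a linking system in the sense of Schrijver (1979). Kratsch and Wahlström (2020) use linear representations of gammoids to preserve exponentially many terminal cuts with polynomially many vertices. Lemma 5 is in a similar spirit, but it bounds how often such information can change.

The sampling step in Lemma 3 is the usual argument that a random sample leaves few matroid elements unspanned; see Karger (1998). We iterate that step across the layers of a ball.

## 6. Concluding Remarks

We determined, up to logarithmic factors, the deterministic worst-case recourse of exact bipartite matching under edge deletions. The cheapest current repair is nearly optimal for every edge density and every loss in matching size covered by Theorem 1.

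Several questions remain. The logarithmic factors are not known to be necessary. The adversary of Theorem 3(a) observes the matching, so randomized policies may do much better in the lossless regime when the deletions are fixed in advance. Lemma 4 uses bipartiteness, and we make no claim for general graphs. Finally, our results do not decide the $O(n\log n)$ conjecture for client arrivals alone.

## Appendix

### A.1 Proof of Lemma 1

A maximum matching leaves $|L|-\nu(G)$ clients and $|R|-\nu(G)$ servers free. Match them to the dummy vertices of index greater than $\nu(G)$, and add the edges $c'_is'_i$ for $i\le\nu(G)$. This gives $\widehat M$. Conversely, every perfect matching of $\widehat G$ matches exactly $|L|-\nu(G)$ original clients to dummy servers. It therefore contains exactly $\nu(G)$ edges of $G$.

Consider an alternating cycle through $e$ with $j$ edges of $\widehat M$. Switching along it gives a perfect matching of $\widehat G-e$. Its restriction $M'$ to $G-e$ has size $\nu(G)$ and satisfies $|M'\setminus M|\le j$.

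Since $|M'|>|M-e|$, the symmetric difference of these two matchings contains an augmenting path for $M-e$. The edges of this path outside $M-e$ lie in $M'\setminus M$. Hence $\ell\le j$. ∎

### A.2 Proof of Lemma 2

By Menger's theorem, there is a set $C$ of size $\kappa(A\cup S,O)$ that meets every path from $A\cup S$ to $O$. By hypothesis, there are $|C|$ disjoint paths from $A$ to $O$. Each contains exactly one node of $C$. For $z\in C$, let $\alpha_z$ be the initial segment that ends at $z$.

Take any family of disjoint paths from $A\cup S$ to $W$. Each meets $C$, because $W\subseteq O$. From each path keep the final segment $\beta_z$ that starts at its last node $z$ in $C$.

Suppose a node $v$ lies on both $\alpha_z$ and $\beta_{z'}$. If $v\notin C$, follow $\alpha_z$ up to $v$ and then follow $\beta_{z'}$. This is a walk from $A$ to $O$ that avoids $C$, which is impossible. So $v\in C$, and then $v=z=z'$.

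The concatenations $\alpha_z\beta_z$ are thus disjoint paths from $A$ to $W$, one for each path of the family. This proves $\kappa(A,W)\ge\kappa(A\cup S,W)$. The reverse inequality is trivial. ∎

### A.3 Proof of Lemma 3

Put $r=h\lambda$. For $0\le j\le r$, let $Z_j$ be the set of nodes at distance exactly $j$ from $S$, and let $F_j=Z_0\cup\dots\cup Z_j$. Thus $F_0=S$ and $F_r=F$.

We work in the matroid with rank function $\rho(X)=\kappa(X,O)$, and write $\rho(X\mid Y)=\rho(X\cup Y)-\rho(Y)$.

If $j\le j'\le r$, every path from $F_j\cup Z_{j'}$ to $O$ meets $Z_{j'}$. Keeping final segments of disjoint paths gives $\rho(F_j\cup Z_{j'})=\rho(Z_{j'})$. Hence
$$F_j\subseteq\operatorname{span}(Z_{j'}). \tag{1}$$

Let $B_1,\dots,B_h$ be independent $(2/\lambda)$-samples of $F$. Put $A_0=\emptyset$ and $A_i=B_1\cup\dots\cup B_i$, and define
$$\gamma(i,j)=\mathbb E\,\rho(F_j\mid A_i).$$
We claim that, for $1\le i\le h$ and $0\le j\le r-\lambda$,
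$$\gamma(i-1,j+\lambda)\ge2\,\gamma(i,j). \tag{2}$$

Let $U=F_{j+\lambda}\setminus\operatorname{span}(A_i)$. For each $j'=j+1,\dots,j+\lambda$, relation (1) gives
$$\rho(F_j\mid A_i)\le\rho(Z_{j'}\mid A_i)\le|Z_{j'}\cap U|.$$
These $\lambda$ layers are disjoint, so
$$\mathbb E|U|\ge\lambda\,\gamma(i,j). \tag{3}$$

Next, let $I$ consist of the nodes $v\in B_i\cap F_{j+\lambda}$ that are not spanned by $A_{i-1}\cup(B_i\setminus\{v\})$. Adding the elements of $I$ to $A_{i-1}$ one at a time raises the rank at every step. Therefore
$$\rho(F_{j+\lambda}\mid A_{i-1})\ge|I|. \tag{4}$$

Fix $v\in F_{j+\lambda}$. The event $v\in B_i$ is independent of the set $A_{i-1}\cup(B_i\setminus\{v\})$, and this set is contained in $A_i$. Hence
$$\Pr[v\in I]\ge\frac2\lambda\,\Pr[v\in U].$$
Summing over $v$ and using (3) and (4) proves (2).

Applying (2) $h$ times gives
$$\mathbb E\,\rho(S\mid A_h)=\gamma(h,0)\le2^{-h}\gamma(0,r)\le2^{-h}n\le\tfrac14 .$$
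Ranks are nonnegative integers, so $A_h$ spans $S$ with probability at least $3/4$.

Finally, $A_h$ is a sample of $F$ with probability $1-(1-2/\lambda)^h\le2h/\lambda\le p$. It can be coupled to be a subset of $A$, and a superset of a set that spans $S$ also spans $S$. ∎

### A.4 Proof of Lemma 4

Write $M=\{c_is_i:0\le i<n\}$ with $e=c_0s_0$. Form a directed graph $D^+$ on $\{0,\dots,n-1\}$, with an arc $i\to j$ whenever $i\ne j$ and $c_is_j$ is an edge of $H$. Its directed cycles correspond to the $M$-alternating cycles of $H$. So every directed cycle through node $0$ has at least $\ell$ nodes.

Let $S$ be the set of out-neighbors of $0$, and let $S'$ be its set of in-neighbors. Let $D=D^+-0$. All distances and values of $\kappa$ below refer to $D$.

**Step 1: two disjoint balls.** Put $\lambda=\lfloor(\ell-3)/(2h)\rfloor$ and $r=h\lambda$. Since $\ell\ge8h^2$ and $h\ge2$,
$$\lambda\ge\frac{\ell-3-2h}{2h}\ge\frac{\ell}{4h}\ge2h,
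\qquad\text{and so}\qquad \frac{2h}{\lambda}\le p\le1 .$$

Let $F$ be the set of nodes at distance at most $r$ from $S$. Let $F'$ be the set of nodes from which $S'$ is at distance at most $r$. A common node would give a path from $S$ to $S'$ with at most $2r+1$ nodes. This would close a cycle through $0$ with at most $2r+2<\ell$ nodes. Hence $F\cap F'=\emptyset$.

**Step 2: a linkage that cannot be enlarged.** Define
$$A=\{i\in F:s_i\in Q\},\qquad B=\{i\in F':c_i\in P\}.$$
These are $p$-samples of $F$ and $F'$. Let $O$ and $O'$ be the complements of $F$ and $F'$ in $D$. Apply Lemma 3 to $D$ and to its reverse. With probability at least $1/2$, both
$$\kappa(A\cup S,O)=\kappa(A,O)\qquad\text{and}\qquad\kappa(O',B\cup S')=\kappa(O',B).$$

Assume that both hold. By Step 1, $B\cup S'\subseteq O$ and $A\subseteq O'$. Lemma 2, applied to $D$ and then to its reverse, gives
$$\kappa(A\cup S,\,B\cup S')=\kappa(A,\,B\cup S')=\kappa(A,B)=:w. \tag{5}$$

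Choose $w$ disjoint paths from $A$ to $B$. Let $A^*$ be their set of first nodes and $B^*$ their set of last nodes. These two sets are disjoint. Put
$$Y=\{s_i:i\in A^*\}\subseteq Q,\qquad X=\{c_i:i\in B^*\}\subseteq P.$$

**Step 3: $H-X-Y$ has a perfect matching.** For each arc $i\to j$ of the chosen paths, use the edge $c_is_j$. For each node $i$ outside the paths, including node $0$, use $c_is_i$. These edges cover every vertex outside $X\cup Y$ exactly once.

**Step 4: $(H-e)-X-Y$ has no perfect matching.** Suppose that $M'$ is one. Select the arcs $i\to j$ of $D^+$ with $c_is_j\in M'$. Among the selected arcs:

- a node of $A^*$ has one outgoing arc and no incoming arc;
- a node of $B^*$ has one incoming arc and no outgoing arc;
- every other node has either one of each or neither;
- node $0$ has one of each, because $e\notin M'$.

The selected arcs therefore form $w$ disjoint paths from $A^*$ to $B^*$, together with disjoint cycles. Node $0$ lies on a cycle or in the interior of a path.

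Remove node $0$. In the first case, its cycle becomes a path from $S$ to $S'$. In the second case, its path splits into one from $A^*$ to $S'$ and one from $S$ to $B^*$. In both cases $D$ contains $w+1$ disjoint paths from $A\cup S$ to $B\cup S'$, contradicting (5).

Steps 3 and 4 show that $e$ is visible. ∎

### A.5 Proof of Lemma 5

**a)** Let the neutral update turn $G$ into $G'=G-e$. Setting $x_e=0$ turns $\mathbf A(G)$ into $\mathbf A(G')$, whose determinant is nonzero. The substitution therefore extends to a ring homomorphism
$$\varphi:\ \mathbb Q[x]\big[1/\det\mathbf A(G)\big]\longrightarrow\mathbb Q(x).$$
By Cramer's rule, the entries of $\mathbf T(G)$ lie in its domain, and $\varphi(\mathbf T(G))=\mathbf T(G')$.

Let $u=\delta(G')$. Choose entries $y_1,\dots,y_u$ of $\mathbf T(G)$ whose images under $\varphi$ are algebraically independent. Any polynomial relation among the $y_i$ would pass to their images. So the $y_i$ are algebraically independent, and $\delta(G)\ge u$.

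Now suppose that $e$ is visible, with witnesses $X$ and $Y$. Necessarily $|X|=|Y|$. Jacobi's identity for complementary minors gives
$$z:=\det\mathbf T(G)[Y,X]=\pm\,\frac{\det\mathbf A(G)[\widehat L\setminus X,\ \widehat R\setminus Y]}{\det\mathbf A(G)} .$$
The definition of visibility implies $z\ne0$ and $\varphi(z)=0$.

If $y_1,\dots,y_u,z$ were algebraically dependent, there would be a relation
$$\sum_i f_i(y_1,\dots,y_u)\,z^i=0$$
with polynomials $f_i$ over $\mathbb Q$, not all zero. Since $z\ne0$, we may divide by a power of $z$ and assume $f_0\ne0$. Applying $\varphi$ gives $f_0(\varphi(y_1),\dots,\varphi(y_u))=0$, contrary to the choice of the $y_i$.

The element $z$ belongs to the field generated by the entries of $\mathbf T(G)$. Hence $\delta(G)\ge u+1$.

**b)** Let a critical update turn $G$ into $G'$. The edges it changes lie in one row or one column of $\mathbf A$. If $\nu$ changes, it changes by one, and this affects one further row and one further column. Thus $\mathbf A(G)-\mathbf A(G')$ has rank at most three over $\mathbb Q(x)$. So does
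$$\mathbf A(G')^{-1}-\mathbf A(G)^{-1}=\mathbf A(G')^{-1}\big(\mathbf A(G)-\mathbf A(G')\big)\mathbf A(G)^{-1}.$$

It follows that $\mathbf T(G')=\mathbf T(G)+\mathbf U\mathbf V$, for matrices over $\mathbb Q(x)$ of sizes $|Q|\times3$ and $3\times|P|$. The entries of $\mathbf T(G')$ therefore lie in the field generated by the entries of $\mathbf T(G)$ and $3(|P|+|Q|)$ further elements. Each further element adds at most one to the transcendence degree. ∎

### A.6 Proof of Theorem 2

Fix the entire run, including its graphs and matchings. Only then draw independent $p$-samples $P\subseteq\widehat L$ and $Q\subseteq\widehat R$, with $p=8h^2/\ell$. The ports are thus independent of the run, however the adversary chose its updates.

Let $V$ be the number of neutral updates that delete an edge visible in the padded graph just before the update. By Lemmas 1 and 4, each update counted by $N(\ell)$ contributes to $V$ with probability at least $1/2$. Therefore
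$$\mathbb E V\ge N(\ell)/2 .$$

The dimension starts at no more than $|P||Q|$ and is never negative. By Lemma 5, for every choice of ports,
$$V\le|P||Q|+3k(|P|+|Q|).$$
Taking expectations gives $N(\ell)\le2(pn)^2+12k\,pn$. Substituting the value of $p$ proves the theorem. ∎

### A.7 Proof of Theorem 3

**a)** Take $g$ disjoint paths. Each has $a$ clients and $a+1$ servers, and both of its ends are servers. Add clients $t_1,\dots,t_g$, called tokens, each adjacent to all $2g$ ends. This graph has the stated numbers of vertices and edges.

In a perfect matching, each path receives exactly one token, at one of its ends. That end determines the matching inside the path. The two possible matchings inside a path have $a$ edges each and are disjoint.

The adversary works in phases $i=1,\dots,g$. At the start of phase $i$, each of $t_1,\dots,t_{i-1}$ has a single edge, and these edges lead to distinct paths. Call the other $g-i+1$ paths *active*. The tokens $t_i,\dots,t_g$ still have all their edges.

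For each active path, call an end *far* if it is not matched to a token at the start of the phase. The adversary proceeds as follows.

1. It deletes, one at a time, all edges of $t_i$ except those to far ends of active paths.
2. While $t_i$ has more than one edge, it deletes the edge that currently matches $t_i$.

Throughout the phase, $t_i$ has an edge to some active path. The later tokens can fill all the other active paths, so a perfect matching always exists. At the end, $t_i$ has a single edge, which leads to an active path. The conditions for the next phase therefore hold.

Each of the $g-i+1$ edges left after step 1 belongs to the matching at some moment of the phase. At that moment, all $a$ matching edges inside its path differ from those used at the start of the phase. The paths are disjoint, so the phase costs at least $a(g-i+1)$. Summing over the phases gives $a\,g(g+1)/2$.

**b)** Let the path be $v_0,\dots,v_{2q}$. Call the edge $v_jv_{j+1}$ odd or even according to the parity of $j$. Round $i=0,\dots,b-1$ starts with the subpath $v_{2i},\dots,v_{2q-2i}$. It deletes the leftmost remaining edge twice, and then the rightmost remaining edge twice. The second and fourth deletions are critical.

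After the first deletion, the remaining path has a unique maximum matching, consisting of odd edges. After the third, it has a unique maximum matching, consisting of $q-2i-1$ even edges. The round therefore costs at least $q-2i-1\ge q/2$. ∎

### A.8 Proof of Theorem 1

**Upper bound.** Each critical update costs at most $n$. If $d=0$, this suffices. Otherwise put
$$\ell_0=\big\lceil8h^2\big(1+n/\sqrt d\big)\big\rceil .$$

The neutral updates cost $\sum_{\ell=1}^nN(\ell)$ in total. We use $N(\ell)\le d$ for $\ell\le\ell_0$, and Theorem 2 for $\ell>\ell_0$. Since $\sum_{\ell>\ell_0}\ell^{-2}\le1/\ell_0$ and $\sum_{\ell=2}^n\ell^{-1}\le h$,
$$\sum_{\ell=1}^nN(\ell)\le d\ell_0+\frac{128h^4n^2}{\ell_0}+96h^3nk\le9h^2d+24h^2n\sqrt d+96h^3nk .$$

We next check that $d\le n\sqrt d+2nk$. This is clear when $d\le n^2$. In general, $G_0$ has at most $n^2/4$ edges and each insertion adds at most $n$, so $d\le n^2/4+nk$. If $d>n^2$, this gives $d\le\frac43nk$.

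The total recourse is therefore at most
$$33h^2n\sqrt d+(96h^3+18h^2+1)\,nk\le33h^2n\sqrt d+106h^3nk .$$

**Lower bound.** Apply Theorem 3(a) with $g=\lfloor\sqrt m/4\rfloor$ and $a=\lfloor n/(4g)\rfloor$. Since $16\le n\le m\le n^2$, we have $1\le g\le n/4$ and $a\ge1$. The graph has at most $n$ vertices and at most $n/2+m/8\le m$ edges, and no update is critical. The recourse is at least
$$\frac{ag^2}{2}\ge\frac{ng}{16}\ge\frac{n\sqrt m}{128}.$$

This proves the claim when $k\le1$. For $2\le k\le n$, also apply Theorem 3(b) with
$$q=\lfloor(n-1)/2\rfloor,\qquad b=\min\{\lfloor k/2\rfloor,\lfloor q/4\rfloor\}.$$
That input has at most $n$ vertices, at most $m$ edges and at most $k$ critical updates, and it forces recourse $\Omega(nk)$. The more costly of the two inputs forces $\Omega(n\sqrt m+nk)$.

**The three regimes.** The upper bounds follow from the values of $d$ and $k$ in Section 2.2. For the lossless lower bound take $k=0$, and for the decremental one take $k=n$. A decremental input becomes a mixed input when its vertices first arrive one at a time. Theorem 3 holds for every starting matching, so the quadratic lower bound applies in the mixed regime too. ∎
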